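# The Depth of Binary Addition

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the minimum depth of a circuit of two-input AND and OR gates, with free negations, that adds two $n$-bit numbers is
$$\log n+\log\log n\pm O(1),$$
and that this depth is attained with $O(n)$ gates. The lower bound was previously known only for monotone carry circuits. With negations, the best lower bound was $\log n+\Omega(\log\log\log n)$. The linear-size upper bound answers a question of Brenner and Silvanus.

When all two-input gates are allowed, including XOR, we show that the minimum depth is $\log n+(1+o(1))\log\log n$. We also determine the size–depth tradeoff for AND/OR/NOT adders of fan-out two. In that model, linear size costs exactly one more $\log\log n$ in depth, up to an additive constant.

## 1. Introduction

### Model

Logarithms are to base 2 unless another base is shown. Unless stated otherwise, gates have at most two inputs. The basis $B_2$ contains all such gates. The basis $U_2$ contains all of them except XOR and its negation, so it amounts to AND and OR with free negations. Identity gates, called *repeaters*, are allowed in every basis. *Size* is the number of gates. *Depth* is the largest number of gates on an input–output path.

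An *adder* has inputs $a_i,b_i$ for $0\le i<n$ and outputs the $n+1$ bits of $\sum_i(a_i+b_i)2^i$. A *carry circuit* has inputs $g_i,p_i$ and outputs $c_1,\dots,c_n$, where
$$c_0=0,\qquad c_{i+1}=g_i\vee(p_i\wedge c_i).$$
As a function of the $g_i$ and $p_i$, the carry $c_n$ is called an *And-Or path*.

With $g_i=a_i\wedge b_i$ and $p_i=a_i\vee b_i$, the sum bits are $a_i\oplus b_i\oplus c_i$ and $c_n$. So a monotone carry circuit gives an adder over $\{\wedge,\vee,\neg\}$ with $O(n)$ more gates and $O(1)$ more depth.

### Previous results

**Upper bounds.** Khrapchenko [10] constructed adders of linear size and depth $\log n+O(\sqrt{\log n})$. Held and Spirkl [8] achieved the same bounds with fan-out two. Grinchuk [7] obtained depth $\log n+\log\log n+O(1)$, without a linear size bound. Brenner and Silvanus [3] attained that depth with size $O(n\log n)$. For linear size they obtained depth $\log n+\log\log n+\log\log\log n+O(1)$.

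For inputs arriving at times $\tau_i$, put $W=\sum_i2^{\tau_i}$. Brenner and Hermann [2] computed a single carry by time $\log W+\log\log n+\log\log\log n+O(1)$.

**Lower bounds.** Counting inputs gives depth at least $\log(2n)$ over $B_2$ (Winograd [14]). We know of no earlier bound over $B_2$ that exceeds $\log n$ by an unbounded amount.

Commentz-Walter [5] proved a size–depth tradeoff which implies that *monotone* circuits for $c_n$ have depth at least $\log n+\log\log n-O(1)$. Over $\{\wedge,\vee,\neg\}$, Commentz-Walter and Sattler [6] showed that the product of formula size and depth is
$$\Omega\!\left(\frac{n\log n\,\log\log n}{\log\log\log\log n}\right).$$
From this, Khrapchenko [11] derived the depth bound $\log n+\Omega(\log\log\log n)$.

Brenner and Silvanus [3] state two open questions that these results leave. Can inverters help to build adders of small depth? Is depth $\log n+\log\log n+O(1)$ possible in linear size?

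### New results

**Theorem 1 (negations).** For every $n\ge2$, every $U_2$-circuit computing $c_n$, from the $g_i,p_i$ or from the $a_i,b_i$, has depth greater than
$$\log n+\log\log n-4.$$

**Theorem 2 (arbitrary gates).** Every $B_2$-circuit computing $c_n$ has depth at least
$$\log n+\log\log n-\log\log\log n-O(1).$$
More generally, with arbitrary gates of fan-in at most $r$, the depth is at least $\log_r(n\log n/\log\log n)-O_r(1)$.

Both theorems also hold for comparing two $n$-bit numbers. They remain true if every function of a single input pair, such as $a_i\oplus b_i$, is supplied for free.

**Theorem 3 (linear size).** There are monotone carry circuits, and hence adders over $\{\wedge,\vee,\neg\}$, of size $O(n)$ and depth $\log n+\log\log n+O(1)$.

More generally, suppose that input pair $i$ arrives at time $\tau_i\in\mathbb N$ and that each gate takes one time unit. Then a circuit of size $O(n)$ produces all outputs by time $\log W+\log\log n+O(1)$, where $W=\sum_i2^{\tau_i}$.

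**Theorem 4 (fan-out two).** There is a constant $c$ with the following property. For $n\geq 2$ and integers $d\ge\log n+\log\log n+c$, the minimum size of a $U_2$-adder of depth at most $d$, in which all inputs and gates have fan-out at most two, is
$$\Theta\!\left(n+\frac{n^2\log^2n}{2^d}\right).$$

Thus fan-out two allows depth $\log n+\log\log n+O(1)$, and the size needed for that depth is $\Theta(n\log n)$. With fan-out two and linear size, the optimal depth is $\log n+2\log\log n\pm O(1)$.

The lower bounds come from a result on balancing formulas. The And-Or path has a read-once formula. Every Boolean formula of size $s$ can be balanced to depth $O(\log s)$ and size $O(s^{1+\varepsilon})$, for any fixed $\varepsilon>0$ [1, 4]. The next theorem shows that linear size is impossible over every finite basis.

**Theorem 5 (formulas).** For $n\ge 2$ and $d\ge2\lceil\log n\rceil$, the minimum number of leaves of a $U_2$-formula of depth at most $d$ for the And-Or path $c_n$ is
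$$\Theta\!\left(n+\frac{n\log n}{\log(2d/\log n)}\right).$$
With arbitrary gates of fan-in at most $r$, at least $\Omega_r(n\log n/\log d)$ leaves are needed.

## 2. The first-symbol function

Let $S$ be a finite linearly ordered set of *positions*. For $z\in\{0,1,*\}^S$ other than the all-$*$ word, let $\mathrm{first}(z)$ be the first entry of $z$ that is not $*$.

Order the input pairs from most to least significant, and encode
$$0\mapsto(0,0),\qquad 1\mapsto(1,1),\qquad *\mapsto(0,1).$$
Then $c_n=\mathrm{first}(z)$, whether the pairs are read as $(g_i,p_i)$ or as $(a_i,b_i)$. For the comparison $a>b$, use $(0,1)$, $(1,0)$ and $(0,0)$ instead.

A *formula over $S$* is a rooted ordered tree. Each leaf is labelled by a position $i$ and computes an arbitrary Boolean function of $z_i$. We call such a leaf an *occurrence* of $i$. We use two kinds of formulas.

- In an *$r$-formula*, each internal node computes an arbitrary Boolean function of at most $r$ children.
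- In a *$U$-formula*, each internal node has two children $X,Y$ and computes $((X\oplus\alpha)\wedge(Y\oplus\beta))\oplus\gamma$ for some constants $\alpha,\beta,\gamma$. Each child therefore has a *controlling value*, which fixes the value of the node.

Unfolding a circuit of fan-in $r$ for $c_n$ gives an $r$-formula for $\mathrm{first}$ on $n$ positions. A $U_2$-circuit gives a $U$-formula, after we eliminate constants and gates that depend on at most one input. Negations are absorbed into gates or leaves. If the circuit has depth $d$, the formula has depth at most $d$. Its number of leaves is at most the number of paths from the inputs to that output, which is at most $r^d$.

A *restriction* fixes the positions outside some set $S'\subseteq S$. It is *safe* if every position fixed to $0$ or $1$ comes after all positions of $S'$. A safe restriction turns $\mathrm{first}$ on $S$ into $\mathrm{first}$ on $S'$. After elimination of constants, a restricted formula is either constant or a formula of the same kind over $S'$. Neither its depth nor the number of occurrences of any position increases.

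**Lemma 6.** Fix a kind of formula, a depth bound $d$, and numbers $A>0$ and $A'$. Suppose that $\log j\le Ak+A'$ whenever such a formula computes $\mathrm{first}$ on $j$ positions, each occurring at most $k$ times. Then every such formula for $\mathrm{first}$ on $n$ positions has at least $n(\log n-\log e-A')/A$ leaves.

*Proof.* Let $k_1\le\dots\le k_n$ be the occurrence numbers. Keep the $j$ least frequent positions and set the others to $*$. This gives $\log j\le Ak_j+A'$. Sum over $j$ and use $n!\ge(n/e)^n$. ∎

## 3. The lower bound with negations

A subformula of a non-monotone formula for $\mathrm{first}$ need not resemble $\mathrm{first}$. We therefore use induction on families of formulas that determine it jointly.

A family $\mathcal G=(G_1,\dots,G_m)$ of $U$-formulas *decides* $S$ if, on all words other than the all-$*$ word, $\mathrm{first}(z)$ is a function of $(G_1(z),\dots,G_m(z))$. This function is arbitrary. Let $\mathrm{occ}_i(G)$ be the number of occurrences of $i$ in $G$, and define
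$$e_i(\mathcal G)=\sum_{j=1}^m\max\{\mathrm{occ}_i(G_j)-1,\,0\},\qquad \mathrm{cost}(\mathcal G)=m+2\max_{i\in S}e_i(\mathcal G).$$
Suppose we apply a safe restriction and discard constant formulas. The resulting family decides the remaining positions, and its cost has not increased.

**Lemma 7.** If a family of $U$-formulas of depth at most $d$ has cost at most $\kappa$ and decides $S$, then
$$|S|\le N(d,\kappa):=3^\kappa\binom{d+\kappa}{\kappa}-1 .$$

*Proof.* We use induction on $d+\kappa$. Empty sets satisfy the bound, so let $S=\{1,\dots,n\}$ with $n\ge1$. Since $\mathrm{first}$ is not constant, $\kappa\ge m\ge1$.

If $d=0$, every formula is a leaf. Every position must occur, so $n\le m\le\kappa\le3^\kappa-1$.

Now let $d\ge1$. For $1\le t\le n+1$, put
$$Z_t=\{z: z_i=* \text{ for all } i<t\}.$$
Call $t$ *critical* if, for some $G_j$ that is not a leaf, both children of its root are non-constant on $Z_t$. The set $Z_{n+1}$ has one element, so $n+1$ is not critical. Let $\tau$ be the largest critical number, or $0$ if there is none. We bound the positions after $\tau$ and before $\tau$ separately.

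*Positions after $\tau$.* The number $\tau+1$ is not critical. So on $Z_{\tau+1}$, each $G_j$ that is not a leaf is a function of one of its two children. Replace it by that child, and set the positions $1,\dots,\tau$ to $*$. The new family has depth at most $d-1$ and cost at most $\kappa$, and it decides $\{\tau+1,\dots,n\}$. Hence
$$n-\tau\le N(d-1,\kappa).$$
If $\tau=0$, we are done.

*Positions before $\tau$.* Let $\tau\ge1$. Choose a member $G$ of the family whose children $X,Y$ are both non-constant on $Z_\tau$. The positions $1,\dots,\tau-1$ are covered by three subsets:

- $S_1$, those that do not occur in $X$;
- $S_2$, those that do not occur in $Y$;
- $S_3$, those that occur in both.

We show that each has size at most $N(d,\kappa-1)$. In each case we may assume that the set is nonempty.

Since $X$ is non-constant on $Z_\tau$, some $w\in Z_\tau$ gives $X$ its controlling value. Fix all positions outside $S_1$ as in $w$. This restriction is safe, because $w_i=*$ for $i<\tau$. No position of $S_1$ occurs in $X$, so $X$ now always has its controlling value. Thus $G$ is constant and can be discarded, which lowers the cost by at least one. Hence $|S_1|\le N(d,\kappa-1)$. The same argument applies to $S_2$.

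For $S_3$, replace $G$ by the two formulas $X$ and $Y$. The family still decides $S$. Its number of members rises by one, while $e_i$ falls by one for every $i\in S_3$. Now set all positions outside $S_3$ to $*$. The cost is then at most $\kappa+1-2$, so $|S_3|\le N(d,\kappa-1)$.

Adding the bounds, counting $\tau$ itself, and applying Pascal's identity gives
$$n\le N(d-1,\kappa)+1+3N(d,\kappa-1)=N(d,\kappa)-2. \qquad ∎$$

A single formula in which each position occurs at most $k$ times has cost less than $2k$. For $0<\delta<1$, the binomial theorem gives $\binom{d+2k}{2k}\delta^{2k}(1-\delta)^d\le1$. So if such a formula has depth at most $d$ and computes $\mathrm{first}$ on $j$ positions, Lemma 7 gives
$$j\le(3/\delta)^{2k}(1-\delta)^{-d}.$$
By Lemma 6, the number $L$ of leaves of any $U$-formula of depth at most $d$ for $\mathrm{first}$ on $n$ positions satisfies
$$L\ \ge\ n\cdot\frac{\log n-\log e-d\log\frac1{1-\delta}}{2\log(3/\delta)}. \tag{1}$$

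**Proof of Theorem 1.** Put $\lambda=\log n$, and suppose the depth $d$ is at most $\lambda+\log\lambda-4$. The unfolded formula satisfies
$$n\le L\le2^d\le n\lambda/16 .$$
Hence $\lambda\ge16$, and $d\le\lambda+\log(\lambda/16)\le17\lambda/16$.

Take $\delta=1/8$ in (1). We have $\log e<0.1\lambda$, $\log(8/7)<0.2$ and $2\log24<10$. Therefore
$$L\ge n\lambda\cdot\frac{1-0.1-0.2125}{10}>\frac{n\lambda}{16},$$
a contradiction. ∎

**Proof of the first part of Theorem 5.** Again put $\lambda=\log n$. For any $d\ge\lambda$, take $\delta=\lambda/(4d)$. Then $\log\frac1{1-\delta}\le2\delta$, so (1) gives
$$L\ge\frac{n(\lambda/2-\log e)}{2\log(12d/\lambda)}. \tag{2}$$
Together with $L\ge n$, this proves the lower bound.

The upper bound is the usual block form of Horner's rule. Let $R=1+\lfloor d/(2\lceil\lambda\rceil)\rfloor\ge2$. We claim that the carry of at most $R^h$ input pairs has a monotone formula of depth at most $2(R-1)h$ in which each pair occurs at most $h+1$ times.

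For $h=0$ the formula is a single $g_i$. For $h>0$, split the pairs into at most $R$ blocks of length at most $R^{h-1}$. For each block, compute its carry recursively and the AND of its $p_i$ by a balanced tree. Both have depth at most $2(R-1)(h-1)$. Combine these signals by the carry recurrence, using at most $2(R-1)$ further levels. This proves the claim.

Take $h=\lceil\log_Rn\rceil\le\lceil\lambda\rceil$. The depth is at most $d$, and there are at most $n(h+1)$ leaves. Since $\log R=\Omega(\log(2d/\lambda))$, this is the stated bound. ∎

## 4. The lower bound for arbitrary gates

An XOR gate has no controlling value, so we need a different argument. We show that a shallow formula with few occurrences treats some two positions symmetrically. The idea of finding a symmetric restriction of a small formula goes back to Hodes and Specker [9]; see also Pudlák [13]. Here the depth bound allows a direct pigeonhole argument.

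**Lemma 8.** Suppose an $r$-formula of depth at most $d$ computes $\mathrm{first}$ on $n$ positions, each occurring at most $k$ times. Then $n\le K^{2k}$, where $K=2^{r+2}(d+1)^2$.

*Proof.* Write $F_v$ for the function computed at node $v$. Complement every $F_v$ that equals $1$ on the all-$*$ word, and adjust the gates accordingly. Now every node is $0$ on that word, and every gate maps the all-zero input to $0$. The root computes $\mathrm{first}$ or its complement.

For a position $a$, let $T_a$ be the union of the paths from the root to the occurrences of $a$. For $v\in T_a$, define the *signal* $\sigma_a^v:\{0,1\}\to\{0,1\}$ by letting $\sigma_a^v(\alpha)$ be the value of $F_v$ when $z_a=\alpha$ and all other positions are $*$. Define the *type* $\mathrm{tp}_a(v)$ recursively.

- If $v$ is a leaf, its type is $(\text{leaf},\sigma_a^v)$.
- If exactly one child $u$ of $v$ lies in $T_a$, its type is $(\text{pass},\sigma_a^v,\mathrm{tp}_a(u))$. The type does not record which child $u$ is.
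- If the children in $T_a$ are $u_j$ for $j\in J\subseteq\{1,\dots,r\}$, with $|J|\ge2$, its type is $(\text{branch},\sigma_a^v,J,(\mathrm{tp}_a(u_j))_{j\in J})$.

*Claim.* Let $a\ne b$ and $v\in T_a\cap T_b$, and suppose $\mathrm{tp}_a(v)=\mathrm{tp}_b(v)$. Set $z_a=\alpha$, $z_b=\beta$ and all other positions to $*$. Then $F_v$ is a symmetric function of $(\alpha,\beta)\in\{0,1\}^2$.

We prove the claim by induction on the height of $v$. The node $v$ is not a leaf, since a leaf has only one label. All children outside $T_a\cup T_b$ have value $0$.

Suppose first that $T_a$ and $T_b$ contain the same children of $v$. This always holds for a branch type. Each of these children has equal types for $a$ and $b$, so its function is symmetric by induction. Hence $F_v$ is symmetric.

Otherwise $v$ has a pass type, with one child $u\in T_a\setminus T_b$ and another child $u'\in T_b\setminus T_a$. Equality of types gives $\sigma_a^u=\sigma_b^{u'}=:\sigma$. Let $\gamma(\cdot,\cdot)$ be the gate at $v$ as a function of these two children, with all other children set to $0$. Then
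$$F_v=\gamma(\sigma(\alpha),\sigma(\beta)).$$
If $\sigma\equiv0$, this is constant. Otherwise choose $\alpha_0$ with $\sigma(\alpha_0)=1$. Then
$$\gamma(1,0)=\sigma_a^v(\alpha_0)=\sigma_b^v(\alpha_0)=\gamma(0,1).$$
So $\gamma$ is symmetric, and the claim follows.

The function $\mathrm{first}$ is not symmetric in any two positions. Hence the $n$ positions have distinct types at the root. It remains to count these types.

The tree $T_a$ has at most $k$ leaves and at most $k-1$ branch nodes. Partition it into at most $2k-1$ *chains*. Each chain consists of a leaf or branch node, together with the maximal run of pass nodes directly above it.

At a pass node, the gate with its other inputs set to $0$ is either the identity or the constant $0$. So, going up a chain, the signal stays unchanged until it possibly becomes identically zero, and then it stays zero. A chain is therefore described by four items:

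- its number of nodes, with at most $d+1$ possibilities;
- its bottom signal, with $4$ possibilities;
- the number of its nodes carrying that signal, with at most $d+1$ possibilities;
- the set $J$ at its bottom node, taken to be empty for a leaf, with at most $2^r$ possibilities.

There are at most $K$ such descriptions. Their list in depth-first order determines the type at the root. Thus $n\le K+K^2+\dots+K^{2k-1}\le K^{2k}$. ∎

**Proof of Theorem 2 and the second part of Theorem 5.** By Lemmas 6 and 8, the number of leaves satisfies
$$L\ge\frac{n(\log n-\log e)}{2r+4+4\log(d+1)}. \tag{3}$$
Together with $L\ge n$, this completes Theorem 5.

For Theorem 2 we may assume $d\le2\log n$, since otherwise the bound is immediate. Then (3) gives $r^d\ge L=\Omega_r(n\log n/\log\log n)$. ∎

## 5. Optimal depth in linear size

We use the splitting identities that underlie Grinchuk's construction [7] and that of Brenner and Silvanus [3]. The new step is to allow splits at level $\ell$ only on a grid of spacing about $2^\ell/\ell^3$. The rounding losses are then summable. Moreover, so few subproblems remain that we can afford to compute all of them.

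By padding at the most significant end, assume that $n$ is a sufficiently large power of two. We use constant signals freely. Eliminating them afterwards does not increase size, depth or fan-out.

Replace each $p_x$ by $p_x\vee g_x$. This changes no carry and ensures $g_x\le p_x$.

### 5.1 Splitting identities

For $\varepsilon\in\{0,1\}$, let $C^\varepsilon[k,j)$ be the carry leaving positions $k,\dots,j-1$ when the incoming carry is $\varepsilon$. In particular, $C^\varepsilon[k,k)=\varepsilon$. Put
$$P[j,i)=\bigwedge_{j\le x<i}p_x,\qquad Q[j,i)=\bigvee_{j\le x<i}g_x .$$
For $k\le h\le j$, we have
$$C^\varepsilon[k,j)=C^0[h,j)\vee\big(P[h,j)\wedge C^\varepsilon[k,h)\big)=C^1[h,j)\wedge\big(Q[h,j)\vee C^\varepsilon[k,h)\big). \tag{4}$$
Indeed, if all pairs in $[h,j)$ equal $(0,1)$, all three expressions equal $C^\varepsilon[k,h)$. Otherwise, the most significant pair in $[h,j)$ different from $(0,1)$ is $(0,0)$ or $(1,1)$. All three expressions then equal $0$ or $1$, respectively.

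A *triple* is $T=(k,j,i)$ with integers $0\le k\le j\le i\le n$. Its *interval* is $[k,i)$. Its four *functions* are
$$A^\varepsilon(T)=C^\varepsilon[k,j)\wedge P[j,i),\qquad V^\varepsilon(T)=C^\varepsilon[k,j)\vee Q[j,i)\qquad(\varepsilon=0,1).$$
*Splitting* $T$ at $h\in[k,i]$ produces the triples
$$T^+=(h,\max\{h,j\},i),\qquad T^-=(k,\min\{h,j\},\max\{h,j\}).$$
For $h\le j$, identity (4) gives
$$A^\varepsilon(T)=A^1(T^+)\wedge V^\varepsilon(T^-),\qquad V^\varepsilon(T)=V^0(T^+)\vee A^\varepsilon(T^-).$$
For $h>j$, the definitions give
$$A^\varepsilon(T)=A^1(T^+)\wedge A^\varepsilon(T^-),\qquad V^\varepsilon(T)=V^0(T^+)\vee V^\varepsilon(T^-).$$
So each function of $T$ is obtained by one gate from a function of $T^+$ and a function of $T^-$.

For $\ell\ge1$, define multiplicities and weights by
$$\mu_\ell(T,x)=\begin{cases}\ell&x\in[k,j),\\1&x\in[j,i),\\0&\text{otherwise,}\end{cases}\qquad\quad w_\ell(T)=\sum_x\mu_\ell(T,x).$$
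Every split satisfies
$$\mu_\ell(T^+,x)+\mu_\ell(T^-,x)\le\mu_{\ell+1}(T,x)\quad\text{for all }x. \tag{5}$$
To see this, note that the two intervals overlap only if $h<j$, and then the overlap is $[h,j)$. There both sides equal $\ell+1$. Elsewhere the left side equals $\mu_\ell(T,x)$.

### 5.2 The network

Put $D=\lceil\log n+\log\log n\rceil+1$, and let $B$ be the power of two with $D^8\le B<2D^8$. For large $n$, we have $nD\le2^D$ and $B\mid n$. For $10\le\ell\le D$, define
$$M_\ell=2^\ell(1+1/\ell),\qquad q_\ell=2^{\lfloor\log(2^\ell/\ell^3)\rfloor},\qquad f_\ell=\min\{q_\ell,B\}.$$
In this range $2^\ell/\ell^3$ is increasing and exceeds $1$. So $q_\ell$ and $f_\ell$ are integer powers of two, with $q_\ell\mid q_{\ell+1}$ and $f_\ell\mid f_{\ell+1}$. Also,
$$2M_\ell-M_{\ell+1}=\frac{2^{\ell+1}}{\ell(\ell+1)}\ge\frac{2^\ell}{\ell^2}\ge\ell q_\ell. \tag{6}$$

Call $T=(k,j,i)$ *$\ell$-admissible* if the following three conditions hold.

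1. $w_\ell(T)\le M_\ell$.
2. The last entry $i$ is a multiple of $f_\ell$.
3. Each of $k$ and $j$ is a multiple of $q_\ell$ or equals $i$.

**Lemma 9.** Let $10\le\ell<D$. Every $(\ell+1)$-admissible triple is $\ell$-admissible or can be split into two $\ell$-admissible triples.

*Proof.* Conditions 2 and 3 pass from level $\ell+1$ to level $\ell$. So assume $w_\ell(T)>M_\ell$.

Let $H$ consist of $i$ and the multiples of $q_\ell$ in $[k,i]$. It contains $k$ and $j$. Splitting at $i$ gives $w_\ell(T^+)=0$, and splitting at $k$ gives $T^+=T$. Choose the smallest $h\in H$ for which $w_\ell(T^+)\le M_\ell$. Then $h>k$.

The preceding element of $H$ is at distance at most $q_\ell$ from $h$. Splitting there would raise $w_\ell(T^+)$ by at most $\ell q_\ell$. By minimality of $h$, we get $w_\ell(T^+)>M_\ell-\ell q_\ell$. Now (5) and (6) give
$$w_\ell(T^-)<M_{\ell+1}-M_\ell+\ell q_\ell\le M_\ell .$$

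All entries of $T^+$ and $T^-$ lie in $H$, so they are multiples of $f_\ell$. An entry that is not a multiple of $q_\ell$ equals $i=\max H$, and hence equals the last entry of its triple. So both triples satisfy conditions 2 and 3. ∎

We now build a layered network $\mathcal N$ with levels $10,\dots,D$. Level $\ell$ has one node for each of the four functions of each $\ell$-admissible triple.

A node at level 10 depends on at most $M_{10}=O(1)$ positions. We compute it by its own monotone formula of constant size. By Lemma 9, a node at any higher level can be taken to be a repeater, an AND gate or an OR gate fed from the preceding level. Thus $\mathcal N$ has depth $D+O(1)$.

For $i=0,B,\dots,n-B$, the triple $(0,i,i)$ is $D$-admissible, since $Di\le2^D$. We call the level-$D$ node computing $A^0(0,i,i)=c_i$ an *output node*.

To count nodes, note that the interval of an $\ell$-admissible triple has length at most $M_\ell\le2^{\ell+1}$, while $q_\ell>2^{\ell-1}/\ell^3$. So for each $i$ there are $O(\ell^6)$ admissible choices of $(k,j)$. Let $N_\ell$ be the number of level-$\ell$ nodes, and let $N_\ell(x)$ be the number of those whose interval contains $x$. Then
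$$N_\ell=O(n\ell^6/f_\ell),\qquad N_\ell(x)=O(2^\ell\ell^6/f_\ell). \tag{7}$$
Moreover,
$$\sum_{\ell=10}^D\frac{\ell^7}{f_\ell}\le\sum_{\ell\ge10}\frac{2\ell^{10}}{2^\ell}+\frac{D^8}{B}=O(1). \tag{8}$$
Hence $\mathcal N$ has size $O(n)$.

### 5.3 Proof of Theorem 3

Divide the positions into *blocks* $[i,i+B)$, where $B\mid i$. For $i<x\le i+B$, compute
$$c_x=C^0[i,x)\vee\big(P[i,x)\wedge c_i\big), \tag{9}$$
taking $c_i$ from $\mathcal N$.

The *local signals* $C^0[i,x)$ and $P[i,x)$ come from the standard tree prefix circuit [12], which we recall. By (4), the pairs $(C^0,P)$ of two adjacent intervals can be combined with three gates. Take a complete binary tree on the block. Going up, compute the pair of each tree interval. Going down, compute for each tree interval $[u,v)$ the pair of $[i,u)$. The less significant child inherits this pair through repeaters. The other child combines it with the pair of its sibling's interval. One more combination at each leaf gives the local signals.

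This circuit has size $O(B)$ and depth $O(\log B)=O(\log\log n)$, and it uses each signal $O(1)$ times. The complete carry circuit therefore has size $O(n)$ and depth $D+O(1)$. This proves the first statement.

**Arrival times.** Now let $n\ge2$ be arbitrary. Put
$$\theta=\lceil\log(W/n)\rceil,\qquad u_x=\max\{10,\tau_x-\theta\}.$$
Then $\sum_x2^{u_x}\le2^{10}n+W/2^\theta=O(n)$.

On each side of each real position $x$, insert $2^{u_x+1}$ dummy positions with constant pair $(0,1)$. These pass carries on unchanged. Pad the result to a sufficiently large power of two $n'=O(n)$, and apply the construction above to these $n'$ positions.

Consider a node whose interval contains at most one real position $x$. Its function is monotone and $g_x\le p_x$, so it equals $0$, $1$, $g_x$ or $p_x$. Replace the node by that signal. Do the same for the local signals of each block that contains at most one real position.

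We claim that a level-$\ell$ node is ready by time $\theta+\ell+c'$ if all real positions $x$ in its interval satisfy $u_x\le\ell$. Here $c'\ge1$ is a constant, chosen so that the claim holds for $\ell=10$. Let $\ell>10$.

- Suppose some real position in the interval has $u_x=\ell$. The interval has length at most $2^{\ell+1}$, so it contains no other real position. The node has therefore been replaced, and is ready by time $\theta+\ell+1$.
- Otherwise all its real positions have $u_x\le\ell-1$. The intervals of its predecessors are contained in its own, so the claim follows by induction.

Since $2^{u_x}\le n'\le2^D$ for all $x$, the output nodes are ready by time $\theta+D+c'$.

In a block with at least two real positions, each of them satisfies $2^{u_x+1}<B$. The local signals of that block are thus ready by time $\theta+O(\log B)$. In any other block they are ready by time $\theta+D+1$. So all carries are ready by time
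$$\theta+D+O(1)=\log W+\log\log n+O(1). \qquad ∎$$

## 6. Fan-out two

### 6.1 The upper bound in Theorem 4

Fix an integer $t\ge0$ with $2^t\le D$. We construct an adder of fan-out two, depth $D+t+O(1)$ and size $O(nD/2^t)$. As in [8], we duplicate gates so that signals can be distributed without adding levels.

Give each output node of $\mathcal N$ exactly $B/2^t$ copies, and give the other level-$D$ nodes none. Working downwards, give each node $v$ at a lower level
$$\nu(v)=\Big\lceil\tfrac12\sum_{v\to u}\nu(u)\Big\rceil$$
copies. Here $\nu(u)$ is the number of copies of $u$, and the sum runs over the wires leaving $v$. The copies can then be wired so that each feeds at most two wires. Each level-10 copy gets its own formula of constant size.

*Size.* Let $\nu_\ell$ be the total number of copies at level $\ell$. Then $\nu_D=n/2^t$. Each node has at most two incoming wires, so $\nu_\ell\le\nu_{\ell+1}+N_\ell$. By (7) and (8),
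$$\sum_\ell\nu_\ell\le\frac{nD}{2^t}+\sum_\ell\ell N_\ell=O\!\left(\frac{nD}{2^t}\right).$$

*Fan-out of the inputs.* Fix a position $x$. Write $T_v$ for the triple of node $v$, and define
$$\Lambda_\ell=\sum_{v\text{ at level }\ell}\nu(v)\,\mu_\ell(T_v,x).$$
Every node $u$ at level $\ell+1$ satisfies
$$\sum_{v\to u}\mu_\ell(T_v,x)\le\mu_{\ell+1}(T_u,x).$$
For AND and OR gates this is (5), and for repeaters it is immediate. Consequently,
$$\Lambda_\ell\le\tfrac12\Lambda_{\ell+1}+\ell N_\ell(x).$$
Dividing by $2^\ell$ and using (7), we obtain
$$\frac{\Lambda_\ell}{2^\ell}\le\frac{\Lambda_{\ell+1}}{2^{\ell+1}}+O\!\left(\frac{\ell^7}{f_\ell}\right).$$
Since $\Lambda_D\le nD\le2^D$, inequality (8) gives $\Lambda_{10}=O(1)$. So each position is read by only $O(1)$ level-10 formulas.

*Outputs.* Attach a complete binary tree of repeaters, of depth $t$, to each copy of an output node. This takes $O(n)$ gates in total. It supplies the $B$ copies of $c_i$ needed in (9).

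Add the local prefix circuits and the gates that form the $g_x$, the $p_x$ and the sum bits. Every signal outside the copies of $\mathcal N$ and the output trees is used $O(1)$ times. Repeater trees of constant size reduce these fan-outs to two. They add $O(1)$ to the length of any path through $\mathcal N$, and the local circuits keep depth $O(\log B)$.

The resulting adder has size $O(nD/2^t)$ and depth at most $D+t+c''$ for an integer constant $c''$. Given $d\ge D+c''$, choose
$$t=\min\{\lfloor\log D\rfloor,\ d-D-c''\}.$$
Since $D=O(\log n)$ and $2^D=O(n\log n)$, the size is $O(n+n^2\log^2n/2^d)$. ∎

### 6.2 The lower bound in Theorem 4

Consider a $U_2$-adder of fan-out two, size $s$ and depth at most $d$. Its outputs are distinct gates, so $s\ge n$. We may therefore assume that $n$ is large and $d\le3\log n$. We count pairs consisting of an input–output path and a gate on that path.

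Let $n/2\le j\le n$. When all digits with index at least $j$ are set to zero, output bit $j$ equals $c_j$. By (2), the formula obtained by unfolding this output has $\Omega(n\log n)$ leaves. So $\Omega(n\log n)$ paths lead from the inputs to this output.

Since fan-in is at most two, at most $\sqrt n$ of these paths contain at most $\frac12\log n$ gates. Summing over $j$, we find $\Omega(n^2\log n)$ input–output paths that each contain more than $\frac12\log n$ gates. Thus there are $\Omega(n^2\log^2n)$ pairs.

Now fix a gate $v$ on an input–output path. Let $h$ be the largest number of gates on a path from an input to $v$. By the fan-in bound, at most $2^h$ paths lead from inputs to $v$. A path from $v$ to an output contains at most $d-h$ further gates. By the fan-out bound, there are fewer than $2^{d-h+1}$ such paths. So $v$ belongs to at most $2^{d+1}$ pairs.

It follows that $s\cdot2^{d+1}=\Omega(n^2\log^2n)$. ∎

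Using (3) in place of (2), the same proof gives $s\cdot2^d=\Omega(n^2\log^2n/\log\log n)$ over $B_2$. So even with XOR gates, a linear-size adder of fan-out two has depth at least
$$\log n+2\log\log n-\log\log\log n-O(1).$$

## 7. What remains open

Over $U_2$, our bounds are tight up to additive constants in depth and constant factors in size. Over $B_2$, they determine the coefficient of $\log\log n$ but leave an additive gap of $\log\log\log n+O(1)$. We do not know whether XOR gates can save an unbounded number of levels.

The constants in Sections 5 and 6 are large and have not been optimized. We claim no improvement over [3] at practical word lengths.

## References

1. M. L. Bonet and S. R. Buss. Size-depth tradeoffs for Boolean formulae. *Information Processing Letters* 49 (1994), 151–155.
2. U. Brenner and A. Hermann. Faster carry bit computation for adder circuits with prescribed arrival times. arXiv:1710.08267.
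3. U. Brenner and A. Silvanus. Faster linear-size And-Or path and adder circuits. arXiv:2405.12765, 2024.
4. N. H. Bshouty, R. Cleve and W. Eberly. Size-depth tradeoffs for algebraic formulas. *SIAM Journal on Computing* 24 (1995).
5. B. Commentz-Walter. Size-depth tradeoff in monotone Boolean formulae. *Acta Informatica* 12 (1979), 227–243.
6. B. Commentz-Walter and J. Sattler. Size-depth tradeoff in non-monotone Boolean formulae. *Acta Informatica* 14 (1980), 257–269.
7. M. I. Grinchuk. Sharpening an upper bound on the adder and comparator depths. *Journal of Applied and Industrial Mathematics* 3 (2009), 61–67.
8. S. Held and S. T. Spirkl. Binary adder circuits of asymptotically minimum depth, linear size, and fan-out two. arXiv:1503.08659.
9. L. Hodes and E. Specker. Lengths of formulas and elimination of quantifiers I. In *Contributions to Mathematical Logic*, North-Holland, 1968.
10. V. M. Khrapchenko. Asymptotic estimation of addition time of a parallel adder. *Problemy Kibernetiki* 19 (1967).
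11. V. M. Khrapchenko. On one of the possibilities of sharpening estimates for the delay of a parallel adder. *Diskretnyi Analiz i Issledovanie Operatsii*, Ser. 1, 14(1) (2007), 86–93.
12. Yu. P. Ofman. On the algorithmic complexity of discrete functions. *Doklady Akademii Nauk SSSR* 145 (1962).
13. P. Pudlák. Bounds for Hodes–Specker theorem. In *Logic and Machines: Decision Problems and Complexity*, LNCS 171, Springer, 1984.
14. S. Winograd. On the time required to perform addition. *Journal of the ACM* 12 (1965), 277–285.
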